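\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\EE}{{\mathbf E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}

\numberwithin{equation}{section}

\begin{document}

\title[Strong uniqueness for exponential interactions]{On strong uniqueness
for the stochastic quantisation of exponential interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the stochastic quantisation equation, driven by space-time white
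noise, of two-dimensional Euclidean fields with exponential interaction, such
as the H{\o}egh-Krohn and sinh-Gordon models. We prove that its Dirichlet
operator on smooth cylinder functions is essentially self-adjoint, and
$L^p$-unique for every finite $p$. This holds for all charges $a^2\le 8\pi$,
the critical one included, both on the torus and for every tempered Gibbs
measure on the plane. Earlier results on essential self-adjointness for
exponential interactions required a smoothed equation, a finite volume, and a
small charge.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cD$ be a flat square torus $\T$ or the plane $\R^2$, let $A=1-\Delta$,
and consider the stochastic quantisation equation
\begin{equation}\label{eq:sqe}
\dd X(t)+AX(t)\,\dd t+f(X(t))\,\dd t=\sqrt2\,\dd W(t),
\end{equation}
where $W$ is a cylindrical Wiener process in $L^2(\cD)$. We write $\|\cdot\|$
for the norm of $L^2(\cD)$, and $\langle\cdot\,,\cdot\rangle$ for its inner
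product and for the pairing with distributions. The integral of a function $v$
against a measure $N$ is $N(v)$, and $B_r$ is the open disc of radius $r$ about
the origin. The free field $\mu$ is the centred Gaussian measure with
covariance $A^{-1}$. We fix finitely many couplings $\kappa_j>0$ and real
charges $a_j$ with $0<a_j^2\le8\pi$, and define the random measures
\begin{equation}\label{eq:model}
M_j(\phi)=\kappa_j\,{:}\ee^{a_j\phi}{:}\,,\qquad V=\sum_jM_j,\qquad
f=\sum_ja_jM_j .
\end{equation}
Here ${:}\ee^{a\phi}{:}$ is Gaussian multiplicative chaos, which is critical
when $a^2=8\pi$; see Section~\ref{sec:prelim}. We usually omit the argument
$\phi$. One charge gives the H{\o}egh-Krohn model, and two opposite charges
with equal couplings give the sinh-Gordon model.

Test functions are trigonometric polynomials on $\T$ and elements of
$C_c^\infty$ on $\R^2$. Let $\cC$ consist of the cylinder functions
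$F(\phi)=\Phi(\langle\phi,\varphi_1\rangle,\dots,\langle\phi,\varphi_n\rangle)$
with $\Phi\in C_b^\infty(\R^n)$ and test functions $\varphi_i$. Then
$DF=\sum_i\partial_i\Phi\,\varphi_i$, and the Dirichlet operator of
\eqref{eq:sqe} is
\begin{equation}\label{eq:L}
LF=L_0F-f(DF),\qquad L_0F=\Tr D^2F-\langle\phi,A\,DF\rangle,\qquad F\in\cC.
\end{equation}

On the torus the Gibbs measure is $\nu=Z^{-1}\ee^{-V(1)}\mu$. On the plane we
call a probability measure $\nu$ on $\mathcal S'(\R^2)$ a \emph{tempered Gibbs
measure} if it has the following three properties.
\begin{itemize}
\item[(G1)] For every $r$, the law of $\phi|_{B_r}$ under $\nu$ is absolutely
continuous with respect to its law under $\mu$.
\item[(G2)] For every $p<\infty$ there are $C$ and $s$ such that, for $r\ge1$
and $\varphi\in C_c^\infty(B_r)$,
\[
\|V(B_r)\|_{L^p(\nu)}\le Cr^C,\qquad
\|\langle\phi,\varphi\rangle\|_{L^p(\nu)}\le Cr^C\|\varphi\|_{H^s}.
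\]
\item[(G3)] For $F\in\cC$ and every test function $\varphi$,
\begin{equation}\label{eq:ibp}
\int\langle DF,\varphi\rangle\,\dd\nu
=\int F\,\big(\langle\phi,A\varphi\rangle+f(\varphi)\big)\,\dd\nu .
\end{equation}
\end{itemize}
Proposition~\ref{prop:exist} shows that such measures exist for the
H{\o}egh-Krohn and sinh-Gordon models in the whole range of charges.

The strong uniqueness problem asks whether the formula \eqref{eq:L} determines
a single semigroup on $L^p(\nu)$. There are two obstacles. The drift $f$ is a
singular measure, so an $L^2(\cD)$-bound on a gradient $DU$ does not control
$f(DU)$. Moreover, the chaos has only finitely many moments under $\mu$, and at
the critical charge its mean is infinite. What remains is the monotonicity of
$f$.

To exploit it we adapt an idea of Kov\'acs, Larsson, and Lindgren \cite{KLL}.
They analyse a time discretisation of the stochastic Allen--Cahn equation
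through an auxiliary equation with the non-linearity $Rf_k(R\,\cdot)$. There
$f_k$ is the Yosida approximation of the drift, with Lipschitz constant of
order $1/k$, and $R$ is a self-adjoint smoothing operator. Since $R$ stands on
both sides, the one-sided Lipschitz bound survives. It\^o calculus applies to
the auxiliary equation, and estimates that use only the one-sided bound are
uniform in $k$.

We keep this structure and change both ingredients. For $R$ we take a spectral
projection, and we freeze the high modes instead of discarding them, so that
the auxiliary equation contains the exact chaos. For $f_k$ we take
\begin{equation}\label{eq:fk}
f_k=\sum_ja_jN_j,\qquad N_j=\frac{M_j}{1+kM_j(1)} .
\end{equation}
The total variation of $f_k$ is at most $C/k$, so no moments of the chaos under
$\mu$ are needed. The map $f_k$ is monotone, and its derivative is a Markovian
form, consisting of a killing part and a jump part. This gives a maximum
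principle, and thereby a bound on the gradient of the resolvent in the supremum
norm, which can be paired with a measure. Our main result is the following.

\begin{thm}\label{thm:main}
Let $0<a_j^2\le8\pi$ and $\kappa_j>0$. Let $\nu$ be the Gibbs measure on $\T$
or any tempered Gibbs measure on $\R^2$, and let $1\le p<\infty$. Then the
closure of $(L,\cC)$ in $L^p(\nu)$ generates a $C_0$-semigroup of contractions,
and no other $C_0$-semigroup on $L^p(\nu)$ has a generator that extends
$(L,\cC)$. In particular, $(L,\cC)$ is essentially self-adjoint in $L^2(\nu)$,
and there is exactly one Dirichlet form whose generator extends it.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:diss} the operator is densely defined, symmetric, and
dissipative. The space $(1-L)\cC$ is dense in $L^p(\nu)$ by
Theorem~\ref{thm:torus} on the torus and by Theorem~\ref{thm:plane} on the
plane. The Lumer--Phillips theorem shows that the closure is a generator. Any
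generator that extends $L$ extends this closure, and hence equals it.
\end{proof}

Weak solutions of stochastic quantisation equations were constructed by
Dirichlet form methods in \cite{AR}; see \cite{Eb} for the associated notions
of uniqueness. For polynomial interactions, strong uniqueness was first
obtained for a modified equation, in which the drift is multiplied by
$A^{-\gamma}$ and the noise by $A^{-\gamma/2}$ with $\gamma>0$ \cite{LR,DT}.
For the unmodified equation, a restricted form of Markov uniqueness is proved
in \cite{RZZ}. Maximal dissipativity for the quartic model is treated in
\cite{DD} on the torus and, recently, in \cite{Na} on the plane.

The exponential models were constructed for $a^2<4\pi$ in \cite{AHK}. Their
dynamics was solved pathwise in \cite{Ga,ORW,HKK}. The last of these papers
covers one charge $a^2<8\pi$ on the torus and identifies the solution with the
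diffusion of the classical Dirichlet form. As pointed out in \cite{AKMR}, such
results do not imply strong uniqueness. The related question of whether
integration by parts characterises the measure on the plane is studied in
\cite{DGT}. The work closest to ours is that of Albeverio, Kawabi, Mihalache,
and R\"ockner \cite{AKMR}. For the modified equation on the torus, with
$0<\gamma\le1$, they prove $L^p$-uniqueness when
\[
a^2<4\pi\gamma,\qquad 1\le p<\tfrac12\big(1+4\pi\gamma/a^2\big).
\]
Essential self-adjointness thus requires $a^2<4\pi\gamma/3$, and no charge is
left when $\gamma=0$. Theorem~\ref{thm:main} settles the case $\gamma=0$, for
which we know of no earlier proof of essential self-adjointness at any non-zero
charge. We make no claim about $\gamma>0$, where our maximum principle is not
available.

Several other tools are borrowed. Deriving uniqueness from gradient bounds for
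approximating equations is the strategy of \cite{LR,AKMR}. The equation for the
gradient is that of Helffer and Sj\"ostrand \cite{HS}, whose Markovian
structure is well known for lattice fields \cite{NS}. The denominator in
\eqref{eq:fk} resembles the taming of \cite{HJK}, and regularisation by the
Ornstein--Uhlenbeck semigroup is used for transport equations in \cite{AF}.

Section~\ref{sec:prelim} collects the facts on capacity and multiplicative
chaos that we need. In Section~\ref{sec:reform} we introduce the auxiliary
equation and the equation for the gradient of its resolvent. In
Section~\ref{sec:bounds} we remove the projection and bound the gradient
pointwise. In Section~\ref{sec:error} we build cylinder functions from the
resolvent and estimate the error that they leave in the equation $(1-L)U=F$,
first on the torus and then on the plane.

\section{Preliminaries}\label{sec:prelim}

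The Sobolev space $H^s$ has the norm $\|v\|_s=\|A^{s/2}v\|$ and the inner
product $\langle\cdot\,,\cdot\rangle_s$, while $\|\cdot\|_\infty$ is the
supremum norm in the space variable. On $\T$ we fix a real trigonometric
orthonormal basis with $Ae_i=\lambda_ie_i$ and
$1=\lambda_1\le\lambda_2\le\cdots$. We put $\phi_i=\langle\phi,e_i\rangle$,
write $\partial_i$ for the derivative in the direction $e_i$, and let $\Pi_n$
be the projection onto $E_n=\operatorname{span}\{e_1,\dots,e_n\}$.

A measure is \emph{diffuse} if it vanishes on sets of zero $H^1$-capacity. A
function in $H^1$ is always identified with its quasi-continuous
representative, given by the limit of its averages over small discs. This
choice depends measurably on parameters. We use three standard facts
\cite[Chapter~2]{FOT}. The choice commutes with composition by Lipschitz
functions. An inequality between such representatives that holds almost
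everywhere holds quasi-everywhere. Finally, every convergent sequence in $H^1$
has a subsequence that converges quasi-everywhere. For $v\in H^1(\T)$ we set
\[
\|v\|_*=\inf\{\|w\|_1+\|v-w\|_\infty:\ w\in H^1\}.
\]

\begin{lem}\label{lem:diffuse}
Let $N$ be a finite diffuse measure on $\T$ and let $v_m\in H^1$ satisfy
$\|v_m\|_\infty\le C$. If $\|v_m\|_*\to0$, then $N(|v_m|)\to0$. The same holds
for random $N$ and $v_m$, with both limits taken in probability.
\end{lem}

\begin{proof}
Choose $w_m$ with $\|w_m\|_1+\|v_m-w_m\|_\infty\to0$. The $w_m$ are uniformly
bounded, and each subsequence has a further subsequence that tends to zero
$N$-almost everywhere. Dominated convergence gives the first claim. The second
follows by passing to almost surely convergent subsequences.
\end{proof}

Let $\phi_\varepsilon$ be the convolution of $\phi$ with a smooth, radial,
non-negative, compactly supported mollifier at scale $\varepsilon$, and let
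$\sigma_\varepsilon^2$ be the variance of $\phi_\varepsilon(x)$ under $\mu$.
Put $z_\varepsilon=1$ if $a^2<8\pi$ and
$z_\varepsilon=\sqrt{\log(1/\varepsilon)}$ if $a^2=8\pi$. The next theorem
contains everything that we use about the chaos.

\begin{thm}\label{thm:gmc}
Let $0<a^2\le8\pi$. As $\varepsilon\to0$, the measures
$z_\varepsilon\exp(a\phi_\varepsilon-\frac12a^2\sigma_\varepsilon^2)\,\dd x$
converge vaguely in $\mu$-probability to a non-zero Radon measure
${:}\ee^{a\phi}{:}$. The mass of a bounded set has finite moments of every
order in $(0,1)$, and the measure is almost surely diffuse.
\end{thm}

For convergence and moments see \cite{Ka,Be} in the subcritical case and
\cite{DRSV,JS,Po} in the critical case. These works also identify the limit
with the one obtained from the other usual approximations. That the limit
charges no polar set is shown in \cite{GRV} for $a^2<8\pi$ and in \cite{RV} for
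$a^2=8\pi$. This is a local, almost sure property, so it passes between the
free fields on $\R^2$ and $\T$, whose laws are locally equivalent.

We fix a sequence $\varepsilon\to0$ along which the convergence is almost sure
for all the charges $a_j$. If $\Lambda$ is the torus or an open disc, we define
$M_j$ on $\Lambda$ as the vague limit along this sequence when that limit
exists and is finite, and as zero otherwise. This version depends only on
$\phi|_\Lambda$, and $M_j(\phi+h)=\ee^{a_jh}M_j(\phi)$ for \emph{every} $\phi$
and every $h\in C^\infty(\cD)$. By (G1), the $M_j$ are well defined and diffuse
almost surely under any tempered Gibbs measure.

Until the end of Subsection~\ref{subsec:torus} we work on a torus, apart from
Lemma~\ref{lem:diss}, and use only the following two properties.

\begin{assumption}\label{ass:M}
The $a_j$ are non-zero real numbers and the $M_j$ are measurable maps from
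distributions on $\T$ to finite non-negative measures on $\T$, such that
\begin{enumerate}
\item $M_j(\phi+h)=\ee^{a_jh}M_j(\phi)$ for all $\phi$ and all
$h\in C^\infty(\T)$;
\item $M_j(\phi)$ is diffuse for $\mu$-almost every $\phi$.
\end{enumerate}
\end{assumption}

On the torus, the factor $\ee^{-V(1)}$ ensures that $V(1)\in L^p(\nu)$ for all
$p<\infty$. The derivative of this factor in the direction $\varphi$ is the
bounded function $-f(\varphi)\ee^{-V(1)}$, so Gaussian integration by parts
gives \eqref{eq:ibp} on the torus too.

\begin{lem}\label{lem:diss}
Let $\nu$ and $p$ be as in Theorem~\ref{thm:main}. Then $(L,\cC)$ is a densely
defined dissipative operator in $L^p(\nu)$, and it is symmetric in $L^2(\nu)$.
\end{lem}

\begin{proof}
The moment bounds give $L\cC\subset L^p(\nu)$, and $\cC$ is dense by a monotone
class argument. By \eqref{eq:ibp} we have
$\int G\,LF\,\dd\nu=-\int\langle DF,DG\rangle\,\dd\nu$ for $F,G\in\cC$. Hence
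$L$ is symmetric, and in particular well defined on $\nu$-classes. If $\beta$
is smooth and convex and $t>0$, then
\[
\int\beta(F-tLF)\,\dd\nu\ge\int\big(\beta(F)+t\beta''(F)\|DF\|^2\big)\,\dd\nu
\ge\int\beta(F)\,\dd\nu .
\]
Taking $\beta(r)=(r^2+\delta)^{p/2}$ and letting $\delta\to0$, we obtain
$\|F-tLF\|_{L^p(\nu)}\ge\|F\|_{L^p(\nu)}$.
\end{proof}

\section{Reformulation of the problem}\label{sec:reform}

Let Assumption~\ref{ass:M} hold. We fix a cylinder function $F$, in which we
allow arbitrary $\varphi_i\in C^\infty(\T)$, and a smooth function $\vartheta$
with
\[
|DF(\phi)(x)|\le\vartheta(x)\quad\text{for all }\phi,x;
\qquad b:=\|\vartheta\|_\infty .
\]
For $0<k\le\frac12$ let $f_k$ and $N_j$ be as in \eqref{eq:fk}, and define
\[
V_k=\frac1k\sum_j\log\big(1+kM_j(1)\big),\qquad
\nu_k=Z_k^{-1}\ee^{-V_k}\mu,
\]
where $Z_k$ normalises $\nu_k$. For $v,w\in L^2(\T,V)$ put
\[
\cH(v,w)=\sum_ja_j^2\big(N_j(vw)-kN_j(v)N_j(w)\big).
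\]
The auxiliary equation is
\begin{equation}\label{eq:aux}
\dd X+\Pi_nAX\,\dd t+\Pi_nf_k(X)\,\dd t=\sqrt2\,\Pi_n\,\dd W,\qquad X(0)=\phi .
\end{equation}
The component $\phi^\perp=\phi-\Pi_n\phi$ does not move. Thus \eqref{eq:aux} is
an equation in $E_n$ with the symmetric non-linearity
$y\mapsto\Pi_nf_k(\Pi_ny+\phi^\perp)$.

\subsection{Properties of the new drift}

\begin{lem}\label{lem:fprop}
The following statements hold, with $C$ independent of $k$.
\begin{enumerate}
\item\label{it:size} For every bounded Borel function $v$,
\[
|f_k(v)|\le Ck^{-1}\sup|v|,\qquad |(f-f_k)(v)|\le CkV(1)^2\sup|v| .
\]
\item\label{it:smooth} The function $y\mapsto V_k(\phi+y)$ is smooth on $E_n$.
Its first derivative is $f_k$ and its second derivative is $\cH$. For fixed $n$
and $k$, each derivative of positive order is bounded uniformly in $\phi$ and
$y$.
\item\label{it:markov} We have
\begin{equation}\label{eq:markov}
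\begin{aligned}
\cH(v,w)&=\sum_ja_j^2\,\frac{N_j(vw)}{1+kM_j(1)}\\
&\quad+\frac k2\sum_ja_j^2\iint\big(v(x)-v(x')\big)\big(w(x)-w(x')\big)
N_j(\dd x)N_j(\dd x'),
\end{aligned}
\end{equation}
and consequently
\begin{equation}\label{eq:coercive}
\sum_j\frac{a_j^2M_j(v^2)}{(1+kM_j(1))^2}\le\cH(v,v)\le\sum_ja_j^2N_j(v^2).
\end{equation}
\item\label{it:nuk} $\nu_k\ge\ee^{-V(1)}\mu$ and
$\int M_j(1)^2\,\dd\nu_k\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
Item~\eqref{it:size} follows from $N_j(1)\le1/k$ and
$0\le M_j-N_j\le kM_j(1)M_j$.

For Item~\eqref{it:smooth}, note that
\[
1+kM_j(\phi+y)(1)=1+k\int\ee^{a_jy(x)}M_j(\phi)(\dd x).
\]
As a function of $y\in E_n\simeq\R^n$, this is the Laplace transform of a
non-zero finite measure, supported in a bounded set that does not depend on
$\phi$. The derivatives of its logarithm are therefore cumulants of uniformly
bounded random variables. The first two are found by direct differentiation.

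Expanding the double integral and using $1-kN_j(1)=(1+kM_j(1))^{-1}$ gives
Item~\eqref{it:markov}.

Finally, $0\le V_k\le V(1)$, so that $\int\ee^{-V(1)}\,\dd\mu\le Z_k\le1$.
Item~\eqref{it:nuk} follows from this and from
$m^2(1+km)^{-1/k}\le m^2(1+m/2)^{-2}\le4$ for $m\ge0$.
\end{proof}

\subsection{The equation for the gradient}

For $v,w\in L^2(\nu_k)$ we write $\partial_iv=w$ if $w$ is the distributional
derivative of $v$ on almost every line parallel to $e_i$. We use the same
definition in $L^2(\nu_k\otimes\dd x)$. The density of $\nu_k$ is positive and
smooth on each line. Therefore $\partial_i$ is a closed operator, obeys the
chain rule for Lipschitz, piecewise $C^1$ functions, and commutes with
convolution in $x$. In particular,
$\cE(v,w)=\sum_i\int\partial_iv\,\partial_iw\,\dd\nu_k$, on the space where it
is finite, is a Dirichlet form. Its semigroup $P_t$ is contractive on
$L^\infty(\nu_k)$.

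With $X$ the solution of \eqref{eq:aux}, define
\[
u_n(\phi)=\int_0^\infty\ee^{-t}\,\EE F(X(t))\,\dd t,\qquad
g_n=\sum_{i\le n}(\partial_iu_n)\,e_i .
\]

\begin{lem}\label{lem:galerkin}
We have $|u_n|\le\sup|F|$, and $u_n$ is smooth along $E_n$ with bounded
derivatives. It satisfies
\begin{equation}\label{eq:un}
u_n-\sum_{i\le n}(\partial_i^2-\lambda_i\phi_i\partial_i)u_n+f_k(g_n)=F .
\end{equation}
If $h=\sum_{l\le n}h_le_l$ with
$h_l,\partial_1h_l,\dots,\partial_nh_l\in L^2(\nu_k)$, then
\begin{equation}\label{eq:gn}
\begin{aligned}
&\int\Big(\langle g_n,h\rangle+\langle g_n,h\rangle_1
+\sum_{i\le n}\langle\partial_ig_n,\partial_ih\rangle+\cH(g_n,h)\Big)\dd\nu_k\\
&\qquad=\int\langle DF,h\rangle\,\dd\nu_k .
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:fprop}, the map $y\mapsto Ay+\Pi_nf_k(y+\phi^\perp)$ on $E_n$
has bounded derivatives of all positive orders, and its Jacobian is symmetric
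and at least the identity. Hence \eqref{eq:aux} has a unique solution, which is
measurable in $\phi$ and smooth in $\Pi_n\phi$. The propagator of the
linearised equation from time $s$ to time $t$ has norm at most $\ee^{-(t-s)}$.
Each higher derivative of the flow solves the same linear equation, with a
source that is bounded by induction. All derivatives of the flow are thus
bounded uniformly in $t$ and $\phi$, which gives the bounds on $u_n$.

By It\^o's formula and the Markov property, $(1-L_{k,n})u_n=F$, where
\[
L_{k,n}=\sum_{i\le n}\big(\partial_i^2-(\lambda_i\phi_i+f_k(e_i))\partial_i\big).
\]
This is \eqref{eq:un}. Differentiation in the direction $e_l$, $l\le n$, gives
\[
(1+\lambda_l-L_{k,n})\partial_lu_n+\cH(g_n,e_l)=\langle DF,e_l\rangle .
\]
The logarithmic derivative of $\nu_k$ along $e_i$ is
$-\lambda_i\phi_i-f_k(e_i)$. We multiply by $h_l$, integrate by parts along
lines, and sum over $l$ to get \eqref{eq:gn}.
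\end{proof}

\section{Bounds on the gradient}\label{sec:bounds}

\subsection{Removal of the projection}

Let $\cV$ be the space of all $h\in L^2(\nu_k;H^1)$ such that
$h(\phi)\in L^2(\T,V(\phi))$ almost surely and
\[
\|h\|_\cV^2=\int\big(\|h\|_1^2+\cH(h,h)\big)\,\dd\nu_k<\infty .
\]
This is a Hilbert space. Indeed, by \eqref{eq:coercive}, a Cauchy sequence has
a subsequence that converges, for almost every $\phi$, both in $H^1$ and in
$L^2(\T,V(\phi))$. The two limits agree because $V(\phi)$ is diffuse, and
Fatou's lemma gives convergence in $\cV$. Let $\cW$ be the space of $h\in\cV$
with $\sum_i\int\|\partial_ih\|^2\,\dd\nu_k<\infty$.

Taking $h=g_n$ in \eqref{eq:gn} and using Young's inequality, we obtain
\[
\|g_n\|_\cV^2+\sum_{i\le n}\int\|\partial_ig_n\|^2\,\dd\nu_k
\le\tfrac14\|\vartheta\|^2 .
\]
Along a subsequence, $u_n\rightharpoonup u$ in $L^2(\nu_k)$ and
$g_n\rightharpoonup g$ in $\cV$, where $|u|\le\sup|F|$. Since each $\partial_i$
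is closed, $g\in\cW$, and $(\one_{\{i\le n\}}\partial_ig_n)_{i\ge1}$ converges
weakly to $(\partial_ig)_{i\ge1}$ in $\ell^2(L^2(\nu_k\otimes\dd x))$. For each
$k$ we fix one such pair $(u,g)$.

\begin{lem}\label{lem:limit}
For every $h\in\cW$ that is bounded as a function of $(\phi,x)$,
\begin{equation}\label{eq:g}
\int\Big(\langle g,h\rangle+\langle g,h\rangle_1
+\sum_{i\ge1}\langle\partial_ig,\partial_ih\rangle+\cH(g,h)\Big)\dd\nu_k
=\int\langle DF,h\rangle\,\dd\nu_k .
\end{equation}
\end{lem}

\begin{proof}
If $h$ takes values in some $E_n$, then \eqref{eq:g} is the limit of
\eqref{eq:gn}. In general, let $h_m$ be the Fej\'er means of $h$ in $x$. They
have the same bound as $h$. They converge to $h$ in $H^1$ for almost every
$\phi$, and in $L^2(\nu_k;H^1)$. Also
$\sum_i\int\|\partial_i(h_m-h)\|^2\,\dd\nu_k\to0$. By
Lemma~\ref{lem:diffuse}, $N_j((h_m-h)^2)\to0$ almost surely, and this quantity
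is at most $C/k$. By \eqref{eq:coercive} we conclude that $h_m\to h$ in $\cV$,
and \eqref{eq:g} passes to the limit.
\end{proof}

\subsection{Pointwise bounds}

Let $\omega=(1+A)^{-1}\vartheta$, a smooth non-negative function on $\T$.

\begin{prop}\label{prop:max}
For every $k$ we have $\|g\|_\infty\le b$ almost surely. Moreover, the
functions $w_k=(|g|-\omega)^+$ satisfy $\|w_k\|_1\to0$ in $\mu$-probability as
$k\to0$.
\end{prop}

\begin{proof}
Take $h=\min\{(g-b)^+,1\}$ in \eqref{eq:g}. This is a non-decreasing Lipschitz
function of $g$, and $gh\ge0$. The chain rule gives
$\langle\partial_ig,\partial_ih\rangle\ge0$ and
$\langle g,h\rangle_1\ge\langle g,h\rangle$, while \eqref{eq:markov} gives
$\cH(g,h)\ge0$. Hence $\int\langle2g-DF,h\rangle\,\dd\nu_k\le0$. Since
$2g-DF>0$ wherever $h>0$, we get $h=0$, that is, $g\le b$. Equation
\eqref{eq:g} is linear in $(g,DF)$, so $-g\le b$ as well.

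Now take $h=(g-\omega)^+$, which lies between $0$ and $b$. Since
$\langle DF,h\rangle\le\langle\vartheta,h\rangle
=\langle\omega,h\rangle+\langle\omega,h\rangle_1$, we obtain from \eqref{eq:g}
that $\int(\|h\|_1^2+\cH(g,h))\,\dd\nu_k\le0$. As $N_j(gh)\ge0$, the definition
of $\cH$ and Lemma~\ref{lem:fprop}\eqref{it:nuk} yield
\[
\int\|h\|_1^2\,\ee^{-V(1)}\,\dd\mu\le\int\|h\|_1^2\,\dd\nu_k
\le kb^2\sum_ja_j^2\int M_j(1)^2\,\dd\nu_k\le Ck .
\]
The same bound holds for $(-g-\omega)^+$, and $w_k$ is the sum of these two
functions.
\end{proof}

The next lemma is needed only for the plane.

\begin{lem}\label{lem:interior}
Let $\T=\R^2/(4\ell\mathbb Z)^2$ with $\ell\ge10$, and suppose that $\vartheta$
and all the $M_j$ vanish outside $B_\ell$. Then, almost surely, $g$ is smooth
in $O=\T\setminus\overline{B}_{\ell+3}$, and
$\sup_O|\nabla^sg|\le C_sb$ for every integer $s\ge0$. The constants $C_s$ do
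not depend on $k$ or $\ell$.
\end{lem}

\begin{proof}
Let $\eta$ be a smooth function, with derivatives bounded uniformly in $\ell$,
that equals $0$ on $B_{\ell+1}$ and $1$ outside $B_{\ell+2}$. In \eqref{eq:g}
take $h=G\eta e_i$, where $G$ is a bounded function in the domain of $\cE$. The
terms with $\cH$ and $DF$ vanish, so $v=\langle g,\eta e_i\rangle$ satisfies
\[
\cE(v,G)+(1+\lambda_i)\int vG\,\dd\nu_k
=-\int\langle g,[A,\eta]e_i\rangle\,G\,\dd\nu_k .
\]
Such $G$ are dense in the domain of $\cE$. Therefore
\[
\langle g,\eta\varphi\rangle
=-\int_0^\infty\ee^{-t}P_t\langle g,[A,\eta]\ee^{-tA}\varphi\rangle\,\dd t
\]
for $\varphi=e_i$, and by summation for all smooth $\varphi$.

We apply this to a derivative $\partial_x^\alpha\varphi$ of a function
$\varphi\in C_c^\infty(O)$. The coefficients of the first order operator
$[A,\eta]$ are supported at distance at least one from $O$. Each derivative of
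the heat kernel of $\R^2$ is integrable over $\{|x|\ge1\}$, uniformly in $t$.
Hence, almost surely,
\[
|\langle g,\partial_x^\alpha\varphi\rangle|
\le b\sup_{t>0}\big\|[A,\eta]\ee^{-tA}\partial_x^\alpha\varphi\big\|_{L^1(\T)}
\le C_\alpha b\|\varphi\|_{L^1(\T)} .
\]
It remains to let $\varphi$ run through a countable dense set.
\end{proof}

\subsection{The equation under the free field}

The bound on $g$ allows us to replace $\nu_k$ by $\mu$. By a polynomial we mean
a polynomial in finitely many $\phi_i$. We write
$\partial_i^*=\lambda_i\phi_i-\partial_i$, so that
$L_0=-\sum_i\partial_i^*\partial_i$ on polynomials.

\begin{lem}\label{lem:free}
For every polynomial $G$ and every $i$,
\begin{align}
\int u\,\partial_i^*G\,\dd\mu&=\int\langle g,e_i\rangle\,G\,\dd\mu,
\label{eq:free1}\\
\int u\,L_0G\,\dd\mu&=\int\big(u-F+f_k(g)\big)G\,\dd\mu .\label{eq:free2}
\end{align}
\end{lem}

\begin{proof}
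Let $\zeta\in C_c^\infty(-1,2)$ equal $1$ on $[0,1]$. Put
$\zeta_r=\zeta(V(1)/r)$ and $\zeta_r'=r^{-1}\zeta'(V(1)/r)$, so that
$\partial_i\zeta_r=\zeta_r'f(e_i)$. For large $n$, Gaussian integration by
parts and \eqref{eq:un} give
\begin{align*}
\int u_n\big(\zeta_r\,\partial_i^*G-\zeta_r'f(e_i)G\big)\,\dd\mu
&=\int\langle g_n,e_i\rangle\,\zeta_rG\,\dd\mu,\\
-\int\big(\zeta_r\langle g_n,DG\rangle+\zeta_r'f(g_n)G\big)\,\dd\mu
&=\int\big(u_n-F+f_k(g_n)\big)\zeta_rG\,\dd\mu .
\end{align*}
On $\{V(1)\le2r\}$ the density $\dd\mu/\dd\nu_k$ is bounded, and
$V(|v|)^2\le C_r\cH(v,v)$ by \eqref{eq:coercive}. Each term is therefore weakly
continuous in $(u_n,g_n)\in L^2(\nu_k)\times\cV$, and both identities hold for
$(u,g)$.

Now let $r\to\infty$. The functions $u$, $g$, and $f_k(g)$ are bounded, and
\[
|\zeta_r'f(g)|+|\zeta_r'f(e_i)|\le C\one_{\{V(1)\ge r\}} .
\]
By dominated convergence the first identity becomes \eqref{eq:free1}. The
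second shows that the right side of \eqref{eq:free2} equals
$-\int\langle g,DG\rangle\,\dd\mu$. By \eqref{eq:free1}, applied to each
$\partial_iG$, this equals the left side.
\end{proof}

\section{Error bounds}\label{sec:error}

\subsection{The torus}\label{subsec:torus}

Let $T_t$ be the Ornstein--Uhlenbeck semigroup generated by $L_0$ in
$L^2(\mu)$. For $m\ge1$ choose $n=n(m)\ge m$ so large that
$R_m=\Pi_n\ee^{-A/m}$ satisfies
\begin{equation}\label{eq:Rm}
\|R_m\|_{L^\infty\to L^\infty}\le2,\qquad
\|R_m-\ee^{-A/m}\|_{L^2\to H^m}\le1 .
\end{equation}
This is possible because, for fixed $m$, the operators $\Pi_n\ee^{-A/m}$
converge to $\ee^{-A/m}$ in norm from $L^2$ to every $H^s$. Define
\[
S_mv=\EE_\mu\big[T_{1/m}v\,\big|\,\phi_1,\dots,\phi_n\big],\qquad U_m=S_mu .
\]
The $S_m$ are self-adjoint Markov operators on $L^2(\mu)$ that converge
strongly to the identity. They also act on functions with values in a Hilbert
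space. The function $U_m$ is a non-degenerate Gaussian average of a bounded
function of $\phi_1,\dots,\phi_n$, so $U_m\in\cC$.

\begin{lem}\label{lem:smooth}
Fix $k$. The following bounds hold almost surely, uniformly in $m$, and the
limits are in $\mu$-probability as $m\to\infty$.
\begin{enumerate}
\item\label{it:grad} $\|DU_m\|_\infty\le2b$ and $\|DU_m-g\|_*\to0$.
\item\label{it:res} $|(1-L)U_m|\le C_k+CV(1)$ and
$(1-L)U_m\to F+(f-f_k)(g)$.
\item\label{it:loc} In the setting of Lemma~\ref{lem:interior}, let
$\chi\in C_c^\infty(O)$ and $s\ge0$. Then $\|\chi DU_m\|_s$ is bounded by a
constant and $\|\chi(DU_m-g)\|_s\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator $S_m$ is diagonal in the Hermite basis. On polynomials it commutes
with $L_0$ and satisfies
$S_m\partial_i^*=\one_{\{i\le n\}}\ee^{-\lambda_i/m}\partial_i^*S_m$. Applying
Lemma~\ref{lem:free} to $S_mG$, and using that polynomials are dense in
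$L^2(\mu)$, we find
\begin{equation}\label{eq:Um}
DU_m=R_mS_mg,\qquad (1-L_0)U_m=S_m\big(F-f_k(g)\big).
\end{equation}

The bound in Item~\eqref{it:grad} now follows from \eqref{eq:Rm} and
Proposition~\ref{prop:max}. For the limit, let $\Omega_r=\{\|g\|_1>r\}$ and
write $g=g'+g''$ with $g''=\one_{\Omega_r}g$. Then $R_mS_mg'\to g'$ in
$L^2(\mu;H^1)$, while
\[
\|R_mS_mg''-g''\|_\infty\le2b\,S_m\one_{\Omega_r}+b\,\one_{\Omega_r}.
\]
Hence $\limsup_m\int\|DU_m-g\|_*\,\dd\mu\le3b\,\mu(\Omega_r)$. The right side
tends to zero as $r\to\infty$, because $g\in H^1$ almost surely.

By \eqref{eq:Um},
\[
(1-L)U_m=S_m\big(F-f_k(g)\big)+f(DU_m).
\]
The first term is bounded by $\sup|F|+Cb/k$ and converges to $F-f_k(g)$ in
$L^2(\mu)$. The second is bounded by $CbV(1)$, and it converges to $f(g)$ in
probability by Item~\eqref{it:grad} and Lemma~\ref{lem:diffuse}. This proves
Item~\eqref{it:res}.

Since $S_m$ is Markovian, $S_mg$ inherits the bound $b$ and the bounds of
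Lemma~\ref{lem:interior}. The heat kernel is smooth away from the diagonal,
uniformly for small times, so $\chi\ee^{-A/m}S_mg$ is bounded in every $H^s$.
By \eqref{eq:Rm} the same is true of $\chi DU_m$. Since $\|v\|\le C\|v\|_*$,
Item~\eqref{it:loc} follows from Item~\eqref{it:grad} and the inequality
$\|v\|_s^2\le\|v\|\,\|v\|_{2s}$.
\end{proof}

\begin{thm}\label{thm:torus}
Let Assumption~\ref{ass:M} hold, let $\nu=Z^{-1}\ee^{-V(1)}\mu$, and let
$1\le p<\infty$. Then $(1-L)\cC$ is dense in $L^p(\nu)$.
\end{thm}

\begin{proof}
Let $F\in\cC$. By Lemma~\ref{lem:smooth}\eqref{it:res} and dominated
convergence, $F+(f-f_k)(g)$ lies in the closure of $(1-L)\cC$. By
Lemma~\ref{lem:fprop}\eqref{it:size} and Proposition~\ref{prop:max},
\[
\|(f-f_k)(g)\|_{L^p(\nu)}\le Ckb\,\|V(1)\|_{L^{2p}(\nu)}^2 .
\]
Letting $k\to0$, we see that the closure contains $\cC$, which is dense.
\end{proof}

\subsection{The plane}

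From now on $\mu$, $V$, $f$, $L$, and $\cC$ refer to the plane. A Gibbs measure
need not be absolutely continuous with respect to $\mu$, so we transplant the
functions $U_m$ from a large torus. Let $\T=\R^2/(4\ell\mathbb Z)^2$ with
$\ell\ge10$, identified with $[-2\ell,2\ell)^2$, and let $\mu_\T$ be its free
field. Choose smooth functions $\theta,\tilde\theta,\chi\colon\T\to[0,1]$, with
derivatives bounded uniformly in $\ell$, such that
$\theta^2+\tilde\theta^2=1$ and
\[
\theta=\begin{cases}1&\text{on }B_{\ell+6},\\0&\text{outside }B_{\ell+7},\end{cases}
\qquad
\chi=\begin{cases}0&\text{on }B_{\ell+4},\\1&\text{outside }B_{\ell+5}.\end{cases}
\]
We also regard $\theta$ as an element of $C_c^\infty(\R^2)$. For distributions
$\phi$ on $\R^2$ and $\phi'$ on $\T$, define distributions on $\T$ by
\[
\Psi=\theta\phi+\tilde\theta\phi',\qquad
\Xi=[A,\theta]\phi+[A,\tilde\theta]\phi' .
\]
Note that $\Psi=\phi$ on $B_\ell$ and that $\Xi=\chi\Xi$.

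\begin{lem}\label{lem:glue}
The law of $\Psi$ under $\mu\otimes\mu_\T$ is equivalent to $\mu_\T$.
\end{lem}

\begin{proof}
Let $K$ and $K_0$ denote $A^{-1}$ on $\T$ and on $\R^2$, respectively. The
covariance of $\Psi$ is
\[
K'=\theta K_0\theta+\tilde\theta K\tilde\theta
=K-\tfrac12[\theta,[\theta,K]]-\tfrac12[\tilde\theta,[\tilde\theta,K]]
+\theta(K_0-K)\theta .
\]
The double commutators have order $-4$. The last operator has a smooth kernel,
since the kernel of $K$ is the periodisation of that of $K_0$. Thus
$A^{1/2}(K'-K)A^{1/2}$ is bounded from $L^2(\T)$ to $H^2$. It is therefore
Hilbert--Schmidt on $L^2(\T)$, because $\sum_i\lambda_i^{-2}<\infty$. Moreover,
$\langle K'\varphi,\varphi\rangle$ is comparable to
$\|\theta\varphi\|_{-1}^2+\|\tilde\theta\varphi\|_{-1}^2$, and hence to
$\|\varphi\|_{-1}^2$. These are the two conditions of the Feldman--H\'ajek
theorem \cite{Bo}.
\end{proof}

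\begin{thm}\label{thm:plane}
Let $\nu$ be a tempered Gibbs measure on $\R^2$ and let $1\le p<\infty$. Then
$(1-L)\cC$ is dense in $L^p(\nu)$.
\end{thm}

\begin{proof}
We may assume that $p\ge2$. Fix $F\in\cC$ and $\vartheta\in C_c^\infty(\R^2)$
with $\vartheta\ge|DF|$. Let $\ell$ be so large that $\vartheta$ and the test
functions in $F$ are supported in $B_\ell$. Then $F$ is also a cylinder
function on $\T$, and $F(\Psi)=F(\phi)$.

The measure $M_j$ on $B_\ell$ is a function of the field on $B_\ell$. Applying
this function to distributions on $\T$, we obtain measures $M_j^\ell$ on $\T$
that vanish outside $B_\ell$. They satisfy Assumption~\ref{ass:M}; its second
part follows from Lemma~\ref{lem:glue}. Let $f^\ell$, $f_k^\ell$, $L^\ell$,
$g$, and $U_m$ be the corresponding objects on the torus. By (G1) and
Lemma~\ref{lem:glue}, the law of $\Psi$ under $\mathbf P=\nu\otimes\mu_\T$ is
absolutely continuous with respect to $\mu_\T$. Almost sure bounds and limits
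in probability on the torus thus remain valid under $\mathbf P$ when evaluated
at $\Psi$. Also $f^\ell(\Psi)=\one_{B_\ell}f(\phi)$ almost surely.

Write $\EE'$ for integration in $\phi'$, and put
$\hat U_m(\phi)=\EE'U_m(\Psi)$. This is a $C_b^\infty$ function of finitely
many variables $\langle\phi,\theta e_i\rangle$, so $\hat U_m\in\cC$. With all
derivatives of $U_m$ evaluated at $\Psi$, we have
\begin{align*}
L\hat U_m&=\EE'\big[\Tr(\theta^2D^2U_m)-\langle\theta A\phi,DU_m\rangle
-f(\phi)(\theta DU_m)\big],\\
0&=\EE'\big[\Tr(\tilde\theta^2D^2U_m)
-\langle\tilde\theta A\phi',DU_m\rangle\big].
\end{align*}
The second line is Gaussian integration by parts in $\phi'$. We add the two
lines and use $\theta A\phi+\tilde\theta A\phi'=A\Psi-\Xi$ to get
\begin{equation}\label{eq:split}
\begin{aligned}
(1-L)\hat U_m-F
&=\EE'\Big[\big((1-L^\ell)U_m-F\big)(\Psi)-\langle\Xi,\chi DU_m\rangle\\
&\qquad\quad+\int_{|x|\ge\ell}\theta\,DU_m\,\dd f(\phi)\Big].
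\end{aligned}
\end{equation}

In the rest of the proof $C$ is independent of $k$, $m$, and $\ell$. By (G2),
$\|\langle\Xi,e_i\rangle\|_{L^p(\mathbf P)}\le C\ell^C\lambda_i^C$. Since
$\sum_i\lambda_i^{-2}\le C\ell^2$, Minkowski's inequality gives an integer $s$,
independent of $\ell$, such that
\begin{equation}\label{eq:Xi}
\big\|\,\|\Xi\|_{-s}\big\|_{L^p(\mathbf P)}\le C\ell^C .
\end{equation}
Let $m\to\infty$. By Lemmata~\ref{lem:smooth} and \ref{lem:diffuse}, the three
terms in the bracket of \eqref{eq:split} converge in $\mathbf P$-probability to
\[
I_1=(f^\ell-f_k^\ell)(g),\qquad I_2=-\langle\Xi,\chi g\rangle,\qquad
I_3=\int_{|x|\ge\ell}\theta g\,\dd f(\phi).
\]
For fixed $k$ and $\ell$ they are dominated by a multiple of
$1+V(B_{2\ell})+\|\Xi\|_{-s}$, so they converge in $L^p(\mathbf P)$. The
distance $\delta$ in $L^p(\nu)$ from $F$ to $(1-L)\cC$ therefore satisfies
\[
\delta\le\|I_1\|_{L^p(\mathbf P)}+\|I_2\|_{L^p(\mathbf P)}
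+\|I_3\|_{L^p(\mathbf P)} .
\]

The kernel of $(1+A)^{-1}$ on $\R^2$ decays at least as fast as
$\ee^{-\sqrt2|x|}$, and $\vartheta$ has a fixed compact support. Hence
$\omega\le C\ee^{-\ell}$, and so $|g|\le C\ee^{-\ell}+w_k$, on
$\T\setminus B_\ell$. Lemma~\ref{lem:interior} gives
$\|\chi g\|_{2s}\le C\ell$. Using
Lemma~\ref{lem:fprop}\eqref{it:size} for $I_1$ and interpolation for $I_2$, we
obtain
\begin{align*}
|I_1|&\le CkV(B_\ell)^2,\\
|I_2|&\le C\ell^{1/2}\|\Xi\|_{-s}\big(\ell\ee^{-\ell}+\|w_k\|\big)^{1/2},\\
|I_3|&\le C\ee^{-\ell}V(B_{2\ell})+CV(\theta w_k).
\end{align*}
Now let $k\to0$. By Proposition~\ref{prop:max} we have $0\le w_k\le b$ and
$\|w_k\|_1\to0$ in $\mathbf P$-probability. Lemma~\ref{lem:diffuse} shows that
$V(\theta w_k)\to0$ in probability. Dominated convergence, (G2), and
\eqref{eq:Xi} then give $\delta\le C\ell^C\ee^{-\ell/2}$. Since $\ell$ can be
arbitrarily large, $\delta=0$.
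\end{proof}

\subsection{Existence of Gibbs measures on the plane}

We finish by checking that Theorem~\ref{thm:plane} is not vacuous for any
charge. We use Harg\'e's inequality \cite{Ha}: if a probability measure $\pi$
on $\R^n$ has mean $\bar x$ and a log-concave density with respect to a centred
Gaussian measure $\pi_0$, then
$\int G(x-\bar x)\,\dd\pi\le\int G\,\dd\pi_0$ for every convex $G$.

\begin{prop}\label{prop:exist}
Suppose that all charges in \eqref{eq:model} have the same sign, or that the
pairs $(a_j,\kappa_j)$ are symmetric under $a\mapsto-a$. Then there is a
tempered Gibbs measure on $\R^2$.
\end{prop}

\begin{proof}
For a bounded Borel set $\Lambda$ let
$\nu_\Lambda=Z_\Lambda^{-1}\ee^{-V(\Lambda)}\mu$. This measure satisfies
\eqref{eq:ibp} for Schwartz functions $\varphi$, with $\one_\Lambda f$ in place
of $f$. Its mean is therefore
\begin{equation}\label{eq:mean}
\bar\phi_\Lambda=-A^{-1}\int\one_\Lambda f\,\dd\nu_\Lambda .
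\end{equation}
The mean belongs to the Cameron--Martin space $H^1$, because the density of
$\nu_\Lambda$ is bounded. It vanishes in the symmetric case. In both cases
$a_j\bar\phi_\Lambda\le0$ for all $j$, so that
$V(\phi-\bar\phi_\Lambda)\ge V(\phi)$ almost surely.

Let $0\le G\in L^1(\mu)$ be convex along smooth directions. Condition on
finitely many independent Gaussian coordinates
$\langle\phi,\varphi_i\rangle$, $\varphi_i\in C_c^\infty$. The conditional
expectation of $G$ is convex. That of $\ee^{-V(\Lambda)}$ is log-concave, by
Pr\'ekopa's theorem and reverse martingale convergence. Harg\'e's inequality,
martingale convergence, and Fatou's lemma give
\begin{equation}\label{eq:harge}
\int G(\phi-\bar\phi_\Lambda)\,\dd\nu_\Lambda\le\int G\,\dd\mu .
\end{equation}
For a disc $B$ of radius $r$, the function $G=\log(1+V(B))$ is convex, being
the logarithm of a Laplace transform. It is integrable by
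Theorem~\ref{thm:gmc}. Hence $\int\log(1+V(B))\,\dd\nu_\Lambda\le C_r$,
uniformly in $\Lambda$ and in the centre of $B$. Applying this to
$\Lambda\setminus B$ and using Markov's inequality, we find
\begin{equation}\label{eq:expmom}
\int\ee^{V(B\cap\Lambda)}\,\dd\nu_\Lambda
=\Big(\int\ee^{-V(B\cap\Lambda)}\,\dd\nu_{\Lambda\setminus B}\Big)^{-1}\le C_r,
\qquad \nu_\Lambda\le C_r\,\nu_{\Lambda\setminus B}.
\end{equation}
Covering by unit discs gives the first bound of (G2) for $V(B_r\cap\Lambda)$,
uniformly in $\Lambda$. By \eqref{eq:mean} it also gives
$|\langle\bar\phi_\Lambda,\varphi\rangle|\le Cr^2\|\varphi\|_\infty$ for
$\varphi\in C_c^\infty(B_r)$. The second bound of (G2) then follows, again
uniformly, from \eqref{eq:harge} with $G=|\langle\phi,\varphi\rangle|^p$.

By the Markov property of the free field \cite{Ne}, under
$\nu_{\Lambda\setminus B_{3r}}$ we have $\phi=\psi+h$ in $B_{2r}$. Here $\psi$
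is the free field with Dirichlet boundary conditions, and $h$ is an independent
solution of $Ah=0$. Let $\eta\in C_c^\infty(B_{2r})$ equal $1$ on $B_r$. The
mean value property of $h$ and the second bound of (G2) show that
$\|\eta h\|_1$ is bounded in mean square, uniformly in $\Lambda$. By the
Cameron--Martin formula, the laws of $\phi|_{B_r}$ are uniformly absolutely
continuous with respect to the law of $\psi|_{B_r}$. The case
$\Lambda=\emptyset$ shows that the latter is equivalent to the law of
$\phi|_{B_r}$ under $\mu$.

In view of \eqref{eq:expmom}, the densities of $\nu_\Lambda$ with respect to
$\mu$ on $\sigma(\phi|_{B_r})$ are therefore uniformly integrable. Along a
sequence of discs $\Lambda\uparrow\R^2$ they converge weakly in $L^1(\mu)$ for
every integer $r$. By the moment bounds and Minlos' theorem, the limits define
a probability measure on $\mathcal S'(\R^2)$ that satisfies (G1) and (G2). It
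satisfies (G3) because the integrands in \eqref{eq:ibp} depend on the field in
a fixed disc and are bounded in $L^2(\nu_\Lambda)$, uniformly for large
$\Lambda$.
\end{proof}

\end{document}
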